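\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{xcolor}
\usepackage{hyperref}
\definecolor{darkblue}{rgb}{0.0,0,0.7}
\hypersetup{colorlinks=true, citecolor=darkblue, linkcolor=darkblue}
\newcommand{\defnb}[1]{\emph{\color{darkblue}#1}}
\setlist[enumerate]{label=\textnormal{({\roman*})}, ref={\roman*}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\rr{\mathbb R}
\def\zz{\mathbb Z}
\def\bP{\mathbf P}
\def\bE{\mathbf E}
\def\Em{\mathbb E_\mu}
\def\GG{\mathbb G}
\def\one{\mathbf 1}
\def\sg{\mathsf g}
\def\sR{\mathsf R}
\def\ve{\varepsilon}
\def\con{\leftrightarrow}
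\def\ncon{\nleftrightarrow}
\def\tr{{\mathsf T}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\title[Negative correlation and percolation for random forests]{Negative Correlation and Percolation for Random Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the random forest of a weighted graph, whose edges were conjectured by Kahn and by Grimmett and Winkler to be negatively correlated. For spanning trees, negative correlation comes from Kirchhoff's formula. We show that this formula holds for forests, up to a factor $1+O(\ve)$, in every graph whose effective resistances are at most $\ve\le 1/100$. This gives negative correlation up to the same factor, after conditioning on the presence of any number of edges. It also shows that the random forest percolates at low temperature on every uniformly transient graph, and that $p_c=O(1/d)$ for all transient transitive graphs of degree~$d$. We further prove that at low temperature the wired forest of $\zz^d$, $d\ge5$, has infinitely many infinite trees, as predicted by Halberstam and Hutchcroft, and that in every finite graph two edges are negatively correlated up to a factor~$4/3$.
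\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A \defnb{uniform random forest} is an acyclic set of edges of a finite graph, with all such sets equally likely. The edges compete with each other, since each edge that is present makes it easier for the others to close a cycle. For spanning trees this intuition is a theorem, and it is one of many consequences of Kirchhoff's formula. For forests there is no such formula, and both their correlations and their large-scale geometry have been hard to control. This paper shows that Kirchhoff's formula remains approximately true for forests whenever the resistances of the graph are small.

Formally, let $G$ be a finite connected graph, possibly with parallel edges, and with edge weights $w_e>0$. The \defnb{random forest} of $G$, also called the \defnb{arboreal gas}, is the acyclic edge set $F$ with law
\[
\bP(F)\ :=\ \frac{w(F)}{Z},\qquad\text{where}\quad w(F):=\prod_{e\in F}w_e,\quad Z:=\sum_{F}w(F).
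\]
We write $u\con v$ if $u$ and $v$ lie in the same tree of $F$. We write $R(u,v)$ for the effective resistance between $u$ and $v$ when the weights are read as conductances. Removing the edge $e=ab$ from a forest shows that
\begin{equation}\label{eq:edge}
\bP(e\in F)\ =\ w_e\,\bP(a\ncon b).
\end{equation}

\subsection{Negative correlation}

The random forest and the competing urn model are two basic test cases for the theory of negative dependence~\cite{Pem}. They are also related: if each edge is a ball that is dropped into one of its two endpoints, then there are as many possible load vectors as there are forests~\cite{KW}. For urns with arbitrary ball distributions, Kahn and Neiman~\cite{KN} proved conditional negative correlation, and Chan~\cite{Chan} proved conditional negative association by way of the normalized matching property. For forests, already the weakest property of this kind is a well-known problem.

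\begin{conj}[{\cite{Kahn,GW}}]\label{conj:NC}
For all distinct edges $e,f$ of $G$,
\begin{equation}\label{eq:NC}\tag{NC}
\bP(e,f\in F)\ \le\ \bP(e\in F)\,\bP(f\in F).
\end{equation}
\end{conj}

The conjecture holds for series--parallel graphs~\cite{SW} and for unweighted complete graphs~\cite{TZ1,Gup}. For general graphs it holds up to a factor $2$, by the work of Huh, Schr\"oter and Wang~\cite{HSW} and of Br\"and\'en and Huh~\cite{BH}; see also~\cite{CR,TZ2} for recent work. We do not prove Conjecture~\ref{conj:NC}. We prove two approximate forms of it, and the first holds in every graph.

\begin{thm}\label{thm:NC-all}
For all distinct edges $e=ab$ and $f$ of $G$,
\[
\frac{\bP(e,f\in F)}{\bP(e\in F)\,\bP(f\in F)}\ \le\ \min\bigg\{\frac43\,,\ \frac{1}{1-\frac12\bP(a\ncon b)}\bigg\}.
\]
\end{thm}

In an unweighted graph we have $\bP(a\ncon b)=\bP(e\in F)$, and these probabilities sum to less than the number of vertices. So in a graph of large average degree, \eqref{eq:NC} holds up to a factor close to $1$ for most edges $e$ and all $f$.

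The second form allows conditioning on many edges, with an error that does not depend on their number.

\begin{thm}\label{thm:NC-cond}
Suppose that $R(u,v)\le\ve\le 1/100$ for all vertices $u,v$. Then, for every acyclic edge set $S$ and every edge $e\notin S$,
\[
\bP(e\in F\mid S\subseteq F)\ \le\ (1+55\ve)\,\bP(e\in F).
\]
\end{thm}

\subsection{Kirchhoff's formula for forests}

Kirchhoff's formula says that the weighted spanning tree contains $e=ab$ with probability $w_eR(a,b)$. In view of~\eqref{eq:edge}, its analogue for forests would be $\bP(a\ncon b)\approx R(a,b)$. This is our main result.

\begin{thm}\label{thm:main}
Let $\rho$ be a vertex of $G$, and suppose that $R(v,\rho)\le\ve\le 1/100$ for all vertices~$v$. Then, for all~$v$,
\[
(1-3\ve)\,R(v,\rho)\ \le\ \bP(v\ncon\rho)\ \le\ (1+50\ve)\,R(v,\rho).
\]
\end{thm}

There is no assumption on the size, the degrees or the symmetry of $G$. The theorem applies to the uniform forest of a hypercube of large dimension, and to boxes in $\zz^3$ with free boundary and a large constant weight. In each case one tree covers most of the vertices. The lower bound is a Mermin--Wagner estimate in the spirit of~\cite{BCHS}; the main point is the upper bound.

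\subsection{Percolation}\label{ss:perc}

Let $\GG$ be an infinite, connected, locally finite simple graph, and let $V_1\subseteq V_2\subseteq\cdots$ be finite sets that exhaust its vertices. Let $G_n$ be obtained by identifying all vertices outside $V_n$ to one vertex $\rho$, and let $\bP_n$ be the law of the random forest of $G_n$ with all weights equal to $\beta>0$. A \defnb{wired limit} is a subsequential weak limit of the measures $\bP_n$. Let
\[
\sR\ :=\ \sup_v R(v,\infty),
\]
where resistances are computed with unit conductances. The graph $\GG$ is \defnb{uniformly transient} if $\sR<\infty$. Every transient vertex-transitive graph has this property.

The random forest is known to percolate for large $\beta$ on regular trees~\cite{Eas,RX}. Bauerschmidt, Crawford, Helmuth and Swan~\cite{BCHS} showed that it does not percolate on $\zz^2$. Bauerschmidt, Crawford and Helmuth~\cite{BCH} then proved percolation for large $\beta$ on $\zz^d$, $d\ge3$, for limits of tori, by a renormalization group analysis. To our knowledge no general criterion was available. Theorem~\ref{thm:main} provides one.

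\begin{thm}\label{thm:perc}
If $\GG$ is uniformly transient and $\beta\ge100\,\sR$, then
\[
\bP_n(v\con\rho)\ \ge\ 1-\frac{3\sR}{2\beta}\qquad\text{for all $n$ and all $v\in V_n$}.
\]
In every wired limit, $v$ lies in an infinite tree with at least this probability. If instead $\GG$ is recurrent, then $\bP_n(v\con\rho)\to0$ for every $v$ and every $\beta$.
\end{thm}

So a vertex-transitive graph has a phase with long-range order if and only if it is transient. The explicit threshold has further consequences. Write $p_c$ for the critical probability of Bernoulli bond percolation.

\begin{cor}\label{cor:pc}
\begin{enumerate}
\item\label{it:pc1} Every uniformly transient graph has $p_c\le 100\,\sR/(1+100\,\sR)$.
\item\label{it:pc2} There is an absolute constant $C$ such that, on every transient vertex-transitive graph of degree $d$, the wired limits percolate for all $\beta\ge C/d$, and $p_c\le C/d$.
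\item\label{it:pc3} The wired limits of the uniform forest $(\beta=1)$ of $\zz^d$ percolate for all $d\ge100$.
\end{enumerate}
\end{cor}

The inequality $p_c<1$ for uniformly transient graphs is due to Easo, Severo and Tassion~\cite{EST}, extending~\cite{DGRSY}. Part~\eqref{it:pc1} gives a different proof, with a bound that is linear in $\sR$. Easo and Hutchcroft~\cite[\S7]{EH} conjectured that $p_c\le C/d$ for all transitive graphs that are not one-dimensional, and part~\eqref{it:pc2} proves this in the transient case.

Our last result counts the infinite trees. Pemantle~\cite{Pem91} proved that the uniform spanning forest of $\zz^d$ is one tree for $d\le4$ and has infinitely many trees for $d\ge5$. Halberstam and Hutchcroft~\cite{HH} proved that translation-invariant Gibbs measures of the arboreal gas have at most one infinite tree for $d\le4$. They conjectured that there are infinitely many in the supercritical phase for $d\ge5$. We confirm this for wired limits at low temperature. Let $\sg_\infty$ be the Green function of $\GG$.

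\begin{thm}\label{thm:many}
Let $\GG$ be vertex-transitive with $\sum_v\sg_\infty(o,v)^2<\infty$ for a vertex $o$; for example, let $\GG=\zz^d$ with $d\ge5$. If $\beta\ge200\,\sR$, then every wired limit has infinitely many infinite trees almost surely.
\end{thm}

\subsection{Log-concavity}

It was shown in~\cite{BCHS} that connection probabilities of the forest are moments of a positive random field $\psi$ on the vertices. This field is analogous to the mixing field of the vertex-reinforced jump process. Its law is not log-concave in the usual coordinates $\log\psi_v$. Our key observation is that it \emph{is} log-concave in the coordinates of the random Schr\"odinger operator of Sabot, Tarr\`es and Zeng~\cite{STZ}, and that each $\log\psi_v$ is convex in these coordinates.

As a result, the single number $\bP(v\ncon\rho)$ controls the negative moments of $\psi_v$ (Lemma~\ref{lem:neg}). Thomson's principle bounds $\bP(v\ncon\rho)$ by these negative moments in turn, and a continuity argument closes the circle. The combination of exact moment identities with resistance bounds goes back to Disertori, Spencer and Zirnbauer~\cite{DSZ}, who used it within a multiscale induction. Log-concavity takes the place of that induction.

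\medskip

We proceed as follows. Notation and the results we quote are collected in \S\ref{s:prelim}. In \S\ref{s:stable} we derive a correlation inequality from stable polynomials (Lemma~\ref{lem:ray}). In \S\ref{s:lc} we introduce the log-concave measure and prove the main technical lemma (Lemma~\ref{lem:neg}). Theorems~\ref{thm:NC-all}, \ref{thm:NC-cond} and~\ref{thm:main} are proved in \S\ref{s:finite}, and the results of \S\ref{ss:perc} in \S\ref{s:infinite}. Remarks and open problems are in \S\ref{s:finrem}.

\section{Preliminaries and Setup}\label{s:prelim}

\subsection{Rooted graphs}

Let $G$ have vertex set $V\cup\{\rho\}$, where $\rho\notin V$ is the \defnb{root}. Loops are discarded whenever they arise. For $i,j\in V$, let $w_{ij}$ be the total weight of the edges between $i$ and $j$, and let $h_i$ be the total weight of the edges between $i$ and $\rho$. Put
\[
W:=(w_{ij})_{i,j\in V},\qquad d_i:=h_i+\sum_{j\in V}w_{ij},\qquad L:=\diag(d)-W.
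\]
For symmetric matrices, we write $A[y]:=\langle y,Ay\rangle$, we write $A\preceq A'$ if $A'-A$ is positive semidefinite, and we write $A\circ A'$ for the entrywise product.

A tree of $F$ is \defnb{free} if it does not contain $\rho$; a single vertex counts as a tree. Let $B_F$ be the matrix with rows indexed by $V$ whose columns are the indicator vectors of the free trees. For $u,v\in V$, define
\[
m_v\ :=\ \bP(v\con\rho),\qquad \tau(u,v)\ :=\ \bP(u\con v,\ v\ncon\rho).
\]
Then
\begin{equation}\label{eq:tau}
\tau[y]=\bE\,|B_F^\tr y|^2,\qquad \tau(v,v)=1-m_v,\qquad m=\tau h.
\end{equation}
The last identity follows by removing the final edge of the path from $v$ to $\rho$.

For $S\subseteq V$, let $G_S$ be the graph in which $S$ is \defnb{wired}, that is, identified with $\rho$. Let $Z_S$ be its partition function. The forests of $G_S$ are exactly the forests of $G$ in which the vertices of $S\cup\{\rho\}$ lie in distinct trees. Conditioning on a set of edges being present amounts to contracting them. In particular,
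\begin{equation}\label{eq:paths}
\tau(u,v)\ =\ \sum_{P}w(P)\,\frac{Z_P}{Z},
\end{equation}
where $P$ runs over the self-avoiding paths from $u$ to $v$ inside $V$, and $Z_P$ refers to the vertex set of~$P$.

\subsection{Electrical networks}

For the facts in this subsection see~\cite[Ch.~2]{LP}. The \defnb{Green matrix} $\sg:=L^{-1}$ satisfies $0\le\sg(u,v)\le\sg(v,v)=R(v,\rho)$. Orient the edges arbitrarily, and let $I^v$ be the unit current from $v$ to $\rho$. Then
\begin{equation}\label{eq:gram}
\sum_e\frac{I^u_e\,I^v_e}{w_e}\ =\ \sg(u,v).
\end{equation}
Let $c$ be any other positive conductances on the edges, and let $L_c$ be the corresponding matrix~$L$. The principles of Dirichlet and Thomson give
\begin{equation}\label{eq:DT}
2\langle z,f\rangle-\sum_{e=ij}c_e(f_i-f_j)^2\ \le\ L_c^{-1}[z]\ \le\ \sum_e\frac1{c_e}\Big(\sum_{v\in V}z_vI^v_e\Big)^2
\end{equation}
for all $z,f\in\rr^V$, where $f_\rho:=0$.

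\subsection{Three known results}

For $x\in\rr^V$, let
\[
H=H_x:=\diag(x)-W,\qquad \Omega:=\{x\in\rr^V\mid H_x\text{ is positive definite}\}.
\]
The first result is an integral from~\cite{STZ}, in its version with a boundary term. In those papers the variable is $x/2$.

\begin{thm}[{\cite{SZ,LW}}]\label{thm:STZ}
For every $\theta\in\rr^V$ with positive entries,
\[
\int_\Omega\exp\Big(-\tfrac12H[\theta]-\tfrac12H^{-1}[h]\Big)\frac{dx}{\sqrt{\det H}}\ =\ (2\pi)^{|V|/2}\,\frac{e^{-\langle\theta,h\rangle}}{\prod_i\theta_i}\,.
\]
\end{thm}

\begin{thm}[{\cite{Pre}}]\label{thm:Pre}
If $f:\rr^n\times\rr\to[0,\infty)$ is log-concave, then so is $t\mapsto\int f(x,t)\,dx$.
\end{thm}

A polynomial is \defnb{stable} if it has no zero at which all variables have positive imaginary part.

\begin{thm}[{\cite{LS,BB,Bra}}]\label{thm:stable}
If $p$ is stable, then applying $1-w\,\partial_i\partial_j$ with $w\ge0$, or setting a variable equal to a real number, gives a polynomial that is stable or zero. If $a+bs+ct+dst$ is a stable polynomial in $s,t$ with real coefficients, then $ad\le bc$.
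\end{thm}

\section{Forests and stable polynomials}\label{s:stable}

The goal of this section is the following inequality, which underlies Theorem~\ref{thm:NC-all} and is also needed for Theorem~\ref{thm:many}. In this section $G$ need not be connected.

\begin{lemma}\label{lem:ray}
For all $y,z\in\rr^V$,
\[
\bE\Big[\,|B_F^\tr y|^2\,|B_F^\tr z|^2-\langle B_F^\tr y,B_F^\tr z\rangle^2\Big]\ \le\ \tau[y]\,\tau[z].
\]
\end{lemma}

\subsection{A determinantal formula}

Let
\[
\mathcal D\ :=\ \prod_{\{i,j\}\subseteq V}\Big(1-w_{ij}\frac{\partial^2}{\partial x_i\partial x_j}\Big).
\]
The next identity is a form of the fermionic representation of forests due to Caracciolo, Jacobsen, Saleur, Sokal and Sportiello~\cite{CJSSS}.

\begin{lemma}\label{lem:det}
For every $V\times V$ matrix $Y$,
\[
\mathcal D\det\big(L+\diag(x)+Y\big)\Big|_{x=\one}\ =\ \sum_Fw(F)\det\big(I+B_F^\tr YB_F\big).
\]
\end{lemma}

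\begin{proof}
We first recall that every matrix $M$ satisfies
\[
\det(L+M)\ =\ \sum_Fw(F)\det(B_F^\tr MB_F).
\]
Indeed, $L$ is the matrix of the quadratic form $\sum_{e=ij}w_e(f_i-f_j)^2$. So the determinant is affine in each $w_e$, and edge sets containing a cycle have coefficient zero. For a forest $F$, take as coordinates the differences $f_i-f_j$ along the edges of $F$ and the value of $f$ at one vertex of each free tree. This change of coordinates is unimodular, and the basis vectors for the second group of coordinates are the columns of $B_F$. This gives the stated coefficient.

Now take $M=\diag(x)+Y$. The matrix $B_F^\tr\diag(x)B_F$ is diagonal, with entries $x(T):=\sum_{i\in T}x_i$. Hence
\[
\det(L+M)\ =\ \sum_Fw(F)\sum_{\mathcal T}\det\big((B_F^\tr YB_F)_{\mathcal T}\big)\prod_{T\notin\mathcal T}x(T),
\]
where $\mathcal T$ runs over sets of free trees, the subscript denotes a principal submatrix, and the product is over the other free trees.

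Apply $\mathcal D$ and set $x=\one$. Each resulting term selects one vertex in each free tree outside $\mathcal T$, and a matching $N$ of $G$ on some of the selected vertices. It carries the factor $(-1)^{|N|}w(N)$. Adding $N$ to $F$ gives a bijection onto the following objects: a forest, a set $\mathcal T$ of its free trees, and a marked vertex or a marked edge in each other free tree. Each marked edge has sign $-1$. A tree has one more vertex than it has edges, so the marks sum to $1$ in every tree. The remaining sum over $\mathcal T$ is $\det(I+B_F^\tr YB_F)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:ray}}

Let $Y:=s\,yy^\tr+t\,zz^\tr$. The polynomial $\det(L+\diag(x)+Y)$ is stable in $(x,s,t)$, because a symmetric matrix with positive definite imaginary part is invertible. By Theorem~\ref{thm:stable} and Lemma~\ref{lem:det}, the nonzero polynomial $\bE\det(I+B_F^\tr YB_F)$ is stable in $(s,t)$. Its constant term is $1$, and its linear coefficients are $\tau[y]$ and $\tau[z]$. Its coefficient of $st$ is the left side of the lemma. The last part of Theorem~\ref{thm:stable} completes the proof. \qed

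\subsection{Wiring}

We record the consequences that will be used later.

\begin{lemma}\label{lem:wire}
\begin{enumerate}
\item\label{it:w1} For $y\in\rr^V$ and $b\in V$, the value of $\tau[y]$ in $G_{\{b\}}$ (with $y_b$ dropped) is at most its value in $G$.
\item\label{it:w2} The ratio $Z_{S\cup\{v\}}/Z_S$ is nonincreasing in $S\subseteq V\setminus\{v\}$. Consequently $Z_{S\cup S'}Z\le Z_SZ_{S'}$ for disjoint $S,S'$.
\item\label{it:w3} For $u,v\notin S$, the value of $\tau(u,v)$ in $G_S$ is at most its value in $G$.
\item\label{it:w4} The probability that $u,u'$ lie in one free tree and $v,v'$ lie in another is at most $\tau(u,u')\,\tau(v,v')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $z=\one_b$ in Lemma~\ref{lem:ray}. The expression under the expectation vanishes if $b\con\rho$. Otherwise it is the sum of $y(T)^2$ over the free trees $T$ that avoid $b$. Given $b\ncon\rho$, the set $F$ is the random forest of $G_{\{b\}}$. Dividing by $\tau(b,b)$ proves~\eqref{it:w1}.

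Part~\eqref{it:w2} is the case $y=\one_v$ of~\eqref{it:w1}, applied in the graphs $G_S$. Part~\eqref{it:w3} follows from \eqref{eq:paths} and~\eqref{it:w2}. The probability in~\eqref{it:w4} equals $\sum w(P)w(P')Z_{P\cup P'}/Z$, summed over disjoint paths $P$ from $u$ to $u'$ and $P'$ from $v$ to $v'$. So it is also bounded by \eqref{eq:paths} and~\eqref{it:w2}.
\end{proof}

\section{Forests and log-concave measures}\label{s:lc}

In this section $G$ is connected. We introduce the measure on which the rest of the paper is based, and prove the moment bounds that follow from its log-concavity.

\subsection{The random field}

\begin{definition}
Let $\mu$ be the probability measure on $\Omega$ with density proportional to
\begin{equation}\label{eq:mu}
\sqrt{\det H}\ \exp\Big(-\tfrac12\sum_{i\in V}x_i-\tfrac12H^{-1}[h]\Big).
\end{equation}
Define $\psi:=H^{-1}h$ and $\psi_\rho:=1$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$.
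\end{definition}

The set $\Omega$ is convex, $\log\det H$ is concave on it, and $(H,y)\mapsto H^{-1}[y]$ is jointly convex. So the density~\eqref{eq:mu} is log-concave.

For $x\in\Omega$, the Perron--Frobenius theorem shows that $\diag(x)^{-1}W$ has spectral radius less than $1$. Therefore
\begin{equation}\label{eq:walk}
\psi_v\ =\ \sum_{k\ge0}\ \sum_{v=v_0,v_1,\ldots,v_k\in V}\frac{w_{v_0v_1}\cdots w_{v_{k-1}v_k}\,h_{v_k}}{x_{v_0}x_{v_1}\cdots x_{v_k}}\,.
\end{equation}
Each nonzero term is log-convex in $x$, and there is at least one such term because $G$ is connected. Hence $\psi_v$ is positive and \emph{$\log\psi_v$ is convex on $\Omega$}.

Let $\Psi:=\diag(\psi_v)_{v\in V}$. The equation $H\psi=h$ shows that $\Psi H\Psi=L_c$ for the conductances $c_e:=w_e\psi_i\psi_j$, where $e=ij$. Thus
\begin{equation}\label{eq:ground}
H^{-1}[y]\ =\ L_c^{-1}[\Psi y].
\end{equation}

The identities in the next lemma are versions of those in~\cite{BCHS}. We include a derivation in our coordinates.

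\begin{lemma}\label{lem:mom}
We have $\Em H^{-1}[y]=\tau[y]$ and $\|H^{-1}[y]\|_{4/3}<\infty$ for all $y\in\rr^V$. For all $v\in V$,
\[
\Em\psi_v=\Em\psi_v^2=m_v,\qquad \Em\psi_v^3=1.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the probability measure proportional to the integrand of Theorem~\ref{thm:STZ} at $\theta=\one$. Then $\mu$ is proportional to $\det H\cdot\nu$. Taking $\theta_i=1-z_i$ in that theorem gives
\[
\mathbb E_\nu\exp\Big(\sum_i\big(z_i-\tfrac12z_i^2\big)x_i\Big)\ =\ \exp\Big(\sum_id_iz_i-\sum_{\{i,j\}}w_{ij}z_iz_j\Big)\prod_i\frac1{1-z_i}
\]
for $z$ near $0$. Comparing the square-free Taylor coefficients, we get
\[
\mathbb E_\nu\prod_i(1+z_ix_i)\ \equiv\ \prod_{\{i,j\}}(1-w_{ij}z_iz_j)\prod_i\big(1+(1+d_i)z_i\big)
\]
modulo the squares $z_i^2$. This says that $\mathbb E_\nu\,p(x)=(\mathcal Dp)(\one+d)$ for every polynomial $p$ that is affine in each variable.

Take $p(x)=\det(H_x+Y)$, and note that $H_{\one+d}=L+I$. Lemma~\ref{lem:det} with $Y=0$ and with $Y=yy^\tr$ gives
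\[
\mathbb E_\nu\det H=Z,\qquad \mathbb E_\nu\big[\det H\cdot(1+H^{-1}[y])\big]=Z\,(1+\tau[y]).
\]
Hence $\Em H^{-1}=\tau$, and $\Em\psi=\tau h=m$ by~\eqref{eq:tau}.

Now condition on all coordinates other than $x_v$. Let $H'$ be the restriction of $H$ to $V\setminus\{v\}$, and let $h'$ and $w'$ be the restrictions of $h$ and $(w_{vj})_j$. Put
\[
\zeta:=x_v-(H')^{-1}[w'],\qquad \eta:=h_v+\langle w',(H')^{-1}h'\rangle.
\]
By Schur complements, $\det H=\zeta\det H'$ and $H^{-1}[h]=(H')^{-1}[h']+\eta^2/\zeta$. Also $H^{-1}(v,v)=1/\zeta$ and $\psi_v=\eta/\zeta$, so $\eta>0$. The conditional density of $\zeta>0$ is proportional to $\zeta^{1/2}e^{-\zeta/2}e^{-\eta^2/(2\zeta)}$.

The last factor is increasing, so $\zeta$ stochastically dominates a $\chi^2$ variable with three degrees of freedom. Thus $\|1/\zeta\|_{4/3}<\infty$. Since $H^{-1}[y]\le|y|^2\operatorname{tr}H^{-1}$, we get $\|H^{-1}[y]\|_{4/3}<\infty$.

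Finally, the conditional density of $\psi_v$ at $t>0$ is proportional to $t^{-5/2}e^{-\eta(t+1/t)/2}$. The substitution $t\mapsto1/t$ shows that $\Em\psi_v^p=\Em\psi_v^{3-p}$ for all $p$. The cases $p=0,1$ finish the proof.
\end{proof}

In particular, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:le1}
\Em[\psi_i\psi_j]\ \le\ 1\qquad\text{for all }i,j\in V\cup\{\rho\}.
\end{equation}

\subsection{Negative moments}

For an integer $p\ge1$ and $0\le s<1/(p+1)$, define
\[
\Phi_p(s)\ :=\ \frac{1-s}{(1+s)^p\,\big(1-(p+1)s\big)}\,.
\]
Its logarithm is
\begin{equation}\label{eq:series}
\log\Phi_p(s)\ =\ \sum_{k\ge2}\frac{(p+1)^k-1+(-1)^kp}{k}\,s^k,
\end{equation}
which has positive coefficients. So $\Phi_p$ is increasing and at least $1$.

The following is our main technical lemma. The comparison in its proof is the sign-change argument of Karlin and Novikoff~\cite{KNo}.

\begin{lemma}\label{lem:neg}
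Let $v\in V$ and $s:=\sqrt{1-m_v}$. If $s<1/(p+1)$, then $\Em\psi_v^{-p}\le\Phi_p(s)$.
\end{lemma}

\begin{proof}
The set $\{(x,r)\in\Omega\times\rr\mid\log\psi_v(x)\le r\}$ is convex. By Theorem~\ref{thm:Pre},
\begin{equation}\label{eq:cdf}
\log\mu(\psi_v\le t)\quad\text{is a concave function of }\log t.
\end{equation}

Note that $s>0$, since the empty forest has positive probability. Let $U$ be uniform on $[0,1]$, and let $X:=(1+s)\,U^{s/(1-s)}$. Direct integration gives
\[
\mathbb EX=\mathbb EX^2=1-s^2=m_v,\qquad \mathbb EX^{-p}=\Phi_p(s).
\]
Let $D(t):=\mu(\psi_v\le t)-\mathbb P(X\le t)$. By Lemma~\ref{lem:mom} the first two moments of $\psi_v$ and $X$ agree, so
\begin{equation}\label{eq:orth}
\int_0^\infty\ell(t)D(t)\,dt\ =\ 0\qquad\text{for every affine function }\ell.
\end{equation}
Also $\Em\psi_v^{-p}-\mathbb EX^{-p}=p\int_0^\infty t^{-p-1}D(t)\,dt$. We show that this integral is at most $0$.

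For $t\ge1+s$ we have $D(t)\le0$. For $t<1+s$, the function $\log\mathbb P(X\le t)$ is affine in $\log t$. So by~\eqref{eq:cdf} the set $\{t\mid D(t)>0\}$ is an interval. If it is empty we are done. Otherwise, by right continuity, it has endpoints $t_1<t_2$.

If $t_1=0$, then $(t_2-t)D(t)$ is nonnegative with positive integral, contrary to~\eqref{eq:orth}. So $t_1>0$. Let $\ell$ be the affine function that agrees with the convex function $t^{-p-1}$ at $t_1$ and $t_2$. Then $\big(t^{-p-1}-\ell(t)\big)D(t)\le0$ for all $t>0$. Integrating and using~\eqref{eq:orth} proves the lemma.
\end{proof}

\subsection{Linear and quadratic forms}

The two lemmas in this subsection are needed only for Theorem~\ref{thm:many}. Fix $y\in\rr^V$, and write
\[
\Lambda:=\langle y,\psi\rangle,\qquad Q:=H^{-1}[y].
\]
The first lemma is an instance of the Brascamp--Lieb inequality~\cite{BL}, and the second is of the type of Berwald's inequality~\cite{Ber}.

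\begin{lemma}\label{lem:var}
Let $\xi$ be a positive log-concave function on $\Omega$ with $\Em\xi<\infty$, and let $\mu'$ be the probability measure proportional to $\xi\mu$. Then $\Var_{\mu'}\Lambda\le\mathbb E_{\mu'}Q$.
\end{lemma}

\begin{proof}
The function $H^{-1}[h+ty]=H^{-1}[h]+2t\Lambda+t^2Q$ is jointly convex in $(x,t)$. By Theorem~\ref{thm:Pre}, $\phi(t):=\mathbb E_{\mu'}e^{-t\Lambda-t^2Q/2}$ is log-concave, so $\phi(t)\phi(-t)\le\phi(0)^2=1$. With $(\Lambda',Q')$ an independent copy of $(\Lambda,Q)$, this reads
\[
\mathbb E\Big[\cosh\big(t(\Lambda-\Lambda')\big)\,e^{-t^2(Q+Q')/2}\Big]\ \le\ 1.
\]
Using $\cosh u\ge1+u^2/2$ and $1-e^{-u}\le u$, we obtain
\[
\mathbb E\Big[\tfrac12(\Lambda-\Lambda')^2\,e^{-t^2(Q+Q')/2}\Big]\ \le\ \mathbb E_{\mu'}Q.
\]
Let $t\to0$ and apply monotone convergence.
\end{proof}

\begin{lemma}\label{lem:berwald}
We have $\|Q\|_{4/3}\le3\,\tau[y]$.
\end{lemma}

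\begin{proof}
For $t\ge0$ we have $\det(H-tyy^\tr)=(1-tQ)\det H$. For $x\in\Omega$, the matrix $H-tyy^\tr$ is positive definite exactly when $tQ<1$. So Theorem~\ref{thm:Pre} shows that $\phi(t):=\Em(1-tQ)_+^{1/2}$ is log-concave on $[0,\infty)$. It has $\phi(0)=1$, and its right derivative at $0$ is $-a$, where $a:=\tau[y]/2$. Hence $\phi(t)\le e^{-at}$, that is,
\[
\Em\Big[(1-tQ)_+^{1/2}-1+\tfrac12tQ\Big]\ \le\ e^{-at}-1+at.
\]
Put $q:=4/3$. We use the standard continuations of the beta and gamma integrals,
\begin{align*}
\int_0^\infty\Big((1-u)_+^{1/2}-1+\frac u2\Big)\frac{du}{u^{q+1}}&\ =\ \frac{\Gamma(-q)\,\Gamma(3/2)}{\Gamma(3/2-q)},\\
\int_0^\infty\big(e^{-u}-1+u\big)\frac{du}{u^{q+1}}&\ =\ \Gamma(-q)\ >\ 0.
\end{align*}
Integrate the inequality above against $t^{-q-1}dt$. Fubini's theorem applies because $\|Q\|_q<\infty$. This gives $\Em Q^q\le a^q\,\Gamma(1/6)/\Gamma(3/2)\le8a^q$, and $8^{3/4}/2<3$.
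\end{proof}

\section{Proof of Theorems~\ref{thm:NC-all}, \ref{thm:NC-cond} and~\ref{thm:main}}\label{s:finite}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proof-main}

We begin with a lower bound that holds in every connected graph. Combine \eqref{eq:ground} with the left inequality in~\eqref{eq:DT}, and take expectations. By Lemma~\ref{lem:mom} and~\eqref{eq:le1},
\[
\tau[y]\ \ge\ 2\sum_{v\in V}y_vm_vf_v-L[f]\qquad\text{for every }f\in\rr^V.
\]
Optimizing over $f$ gives
\begin{equation}\label{eq:lower}
\tau\ \succeq\ (mm^\tr)\circ\sg,\qquad\text{and in particular}\qquad 1-m_v\ \ge\ m_v^2\,R(v,\rho).
\end{equation}

For the upper bound, let $\delta:=\max_v(1-m_v)$. We claim that
\begin{equation}\label{eq:boot}
\text{if }\ \delta\le\tfrac1{64},\quad\text{then}\quad 1-m_v\ \le\ (1+33\delta)\,R(v,\rho)\quad\text{for all }v\in V.
\end{equation}
By \eqref{eq:ground} and the right inequality in~\eqref{eq:DT},
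\[
1-m_v\ =\ \Em H^{-1}(v,v)\ \le\ \sum_{e=ij}\frac{(I_e^v)^2}{w_e}\ \Em\bigg[\frac{\psi_v^2}{\psi_i\psi_j}\bigg].
\]
Let $s:=\sqrt\delta\le1/8$. H\"older's inequality, Lemma~\ref{lem:mom} and Lemma~\ref{lem:neg} give
\[
\Em\bigg[\frac{\psi_v^2}{\psi_i\psi_j}\bigg]\ \le\ \|\psi_v\|_3^2\ \|\psi_i^{-1}\|_6\ \|\psi_j^{-1}\|_6\ \le\ \Phi_6(s)^{1/3}.
\]
By~\eqref{eq:series}, the function $\Phi_6(s)^{1/3}$ is a power series with nonnegative coefficients, constant term $1$ and no linear term. At $s=1/8$ it equals $\frac{64}{81}\sqrt[3]7<1+\frac{33}{64}$. It is therefore at most $1+33s^2$ on $[0,1/8]$. Together with~\eqref{eq:gram}, this proves~\eqref{eq:boot}.

Now multiply all weights by $\lambda\ge1$, and let $\delta(\lambda)$ be the resulting value of $\delta$. This is a continuous function of $\lambda$. It tends to $0$ as $\lambda\to\infty$, because the forest then becomes a spanning tree. The resistances to $\rho$ remain at most $1/100$. So if $\delta(\lambda)=1/64$ for some $\lambda\ge1$, then~\eqref{eq:boot} gives
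\[
\frac1{64}\ \le\ \frac{97}{64}\cdot\frac1{100},
\]
which is false. Hence $\delta=\delta(1)<1/64$.

By~\eqref{eq:boot} we now have $\delta\le(1+33\delta)\ve$, so
\begin{equation}\label{eq:delta}
\delta\ \le\ \frac{\ve}{1-33\ve}\ \le\ \frac32\,\ve.
\end{equation}
Substituting this into \eqref{eq:boot} and~\eqref{eq:lower} gives the two bounds of the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:NC-cond}}

Let $e=ab$. Given $S\subseteq F$, the rest of $F$ is the random forest of the contraction $G/S$. We may assume that $e$ is not a loop there. By Rayleigh's monotonicity law, contraction does not increase resistances, so Theorem~\ref{thm:main} applies to both $G$ and $G/S$ with root $a$. Using~\eqref{eq:edge}, we get
\[
\bP(e\in F\mid S\subseteq F)\ \le\ (1+50\ve)\,w_eR(a,b)\ \le\ \frac{1+50\ve}{1-3\ve}\ \bP(e\in F).
\]
The last factor is at most $1+55\ve$. \qed

\subsection{Proof of Theorem~\ref{thm:NC-all}}

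Let $f=cd$, and let $\kappa$ be the ratio in the theorem. We write $\bP_{G'}$ for the law of the random forest of a graph $G'$.

\smallskip
\noindent\textbf{The first bound.}
Add an isolated root to $G$, so that all trees of $G$ are free. Apply Lemma~\ref{lem:ray} with $y=\one_a-\one_b$ and $z=\one_c-\one_d$. The right side is $4\,\bP(a\ncon b)\,\bP(c\ncon d)$.

Let $\mathcal A$ be the event that $e,f\notin F$ and that $F\cup\{e,f\}$ is a forest. On $\mathcal A$, the vectors $B_F^\tr y$ and $B_F^\tr z$ have squared length $2$, and their inner product is $0$ or $\pm1$. The expression under the expectation is thus at least $3$ on $\mathcal A$, and it is always nonnegative. Since $\bP(e,f\in F)=w_ew_f\,\bP(\mathcal A)$, equation~\eqref{eq:edge} gives $\kappa\le4/3$.

\smallskip
\noindent\textbf{The second bound.}
If $e$ and $f$ are parallel, then $\kappa=0$. If they share one vertex, then $\kappa\le1$ by Lemma~\ref{lem:wire}\eqref{it:w2} with that vertex as the root. So let $a,b,c,d$ be distinct. By~\eqref{eq:edge},
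\begin{equation}\label{eq:kappa}
\kappa\ =\ \frac{\bP_{G/e}(c\ncon d)}{\bP(c\ncon d)}\ =\ \frac{\bP_{G/f}(a\ncon b)}{\bP(a\ncon b)}\,.
\end{equation}
The events $\{c\con b\ncon a\}$ and $\{c\con a\ncon b\}$ are disjoint and are contained in $\{a\ncon b\}$. After exchanging $a$ and $b$ if necessary, we may assume that
\begin{equation}\label{eq:half}
\bP_{G/f}(c\con b\ncon a)\ \le\ \tfrac12\,\bP_{G/f}(a\ncon b).
\end{equation}

Take $a$ as the root and $y=\one_c-\one_d$, and put
\[
p:=\bP_{G/f}(c\ncon a),\qquad p':=\bP_{G/e/f}(c\ncon a).
\]
The quantity $|B_F^\tr y|^2$ is $0$ if $c\con d$. It is $2$ if $a,c,d$ lie in three different trees, and it is $1$ otherwise. So $\tau[y]$ equals $(1+p)\,\bP(c\ncon d)$ in $G$, and it equals $(1+p')\,\bP_{G/e}(c\ncon d)$ in $G/e$. Lemma~\ref{lem:wire}\eqref{it:w1} now gives
\begin{equation}\label{eq:pp}
\kappa\ \le\ \frac{1+p}{1+p'}\,.
\end{equation}

In $G/f$, consider the event that $c$ is joined to neither $a$ nor $b$. Given $a\ncon b$, it has probability $p'$. Given that $a$ and $b$ are joined by a specified path, it has probability at most $p'$, by Lemma~\ref{lem:wire}\eqref{it:w2}. With \eqref{eq:half} and~\eqref{eq:kappa}, this gives $p\le p'+\frac12\kappa\,\bP(a\ncon b)$. By~\eqref{eq:pp} we conclude that $\kappa\le1+\frac12\kappa\,\bP(a\ncon b)$, which is the second bound. \qed

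\section{Proof of Theorem~\ref{thm:perc}, Corollary~\ref{cor:pc} and Theorem~\ref{thm:many}}\label{s:infinite}

Throughout this section, a subscript $n$ refers to the graph $G_n$ with weights $\beta$. As $n\to\infty$, the resistance $R_n(v,\rho)$ increases to $R(v,\infty)/\beta$. In the transient case, $\sg_n$ increases entrywise to $\sg_\infty/\beta$.

\subsection{Proof of Theorem~\ref{thm:perc}}

If $\beta\ge100\,\sR$, then~\eqref{eq:delta} holds in $G_n$ with $\ve=\sR/\beta$. This is the first claim. For fixed $r$, the event that the tree of $v$ reaches distance $r$ from $v$ depends on finitely many edges. For large $n$ it contains the event $v\con\rho$. So the bound passes to every wired limit, and we then let $r\to\infty$.

If $\GG$ is recurrent, then $\bP_n(v\con\rho)^2\le1/R_n(v,\rho)\to0$ by~\eqref{eq:lower}. \qed

\subsection{Proof of Corollary~\ref{cor:pc}}

Given the states of all other edges, an edge belongs to $F$ with probability either $0$ or $\beta/(1+\beta)$. So $F$ is stochastically dominated by Bernoulli percolation with parameter $\beta/(1+\beta)$. Part~\eqref{it:pc1} follows from Theorem~\ref{thm:perc} with $\beta=100\,\sR$.

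Tessera and Tointon~\cite{TT} proved that there is an absolute constant $c>0$ with the following property: on every transient vertex-transitive graph, simple random walk never returns to its starting point with probability at least $c$. That probability equals $1/(d\,\sR)$. So $\sR\le1/(cd)$, and part~\eqref{it:pc2} holds with $C=100/c$.

On $\zz^d$, the quantity $2d\,\sR$ is the mean of $\big(1-\frac1d\sum_k\cos\theta_k\big)^{-1}$ over independent uniform angles. By Jensen's inequality it is nonincreasing in $d$, and its classical value for $d=3$ is $1.516\ldots<2$. Hence $\sR\le1/d$ for $d\ge3$, which gives part~\eqref{it:pc3}. \qed

\subsection{An infrared bound}

For Theorem~\ref{thm:many} we need an upper bound on the whole matrix $\tau$, to go with the lower bound~\eqref{eq:lower}.

\begin{prop}\label{prop:IR}
Let $G$ be finite and connected, with $R(v,\rho)\le1/200$ for all $v$. Then
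\[
\tau\ \preceq\ A,\qquad\text{where}\quad A(u,v)\ :=\ m_um_v\,\frac{10\,\sg(u,v)}{1-10\,\sg(u,v)}\,.
\]
\end{prop}

\begin{proof}
Fix an edge $ij$, and let $\xi:=1/(\psi_i\psi_j)$. This function is log-concave on $\Omega$. By~\eqref{eq:delta} we have $\delta\le1/100$, so Lemma~\ref{lem:neg} gives $\|\xi\|_4^4\le\Phi_8(1/10)\le9$. In particular $\|\xi\|_2\le\|\xi\|_4\le2$. Also $\Em\xi\ge1$, by~\eqref{eq:le1} and Jensen's inequality.

Let $y\in\rr^V$, and let $\Lambda$ and $Q$ be as in Lemma~\ref{lem:var}. That lemma gives
\[
\Em[\xi\Lambda^2]\ \le\ \Em[\xi Q]+\frac{(\Em[\xi\Lambda])^2}{\Em\xi}\ \le\ 2\,\|Q\|_{4/3}+4\,\Em\Lambda^2.
\]
The same lemma with the weight $1$ gives $\Em\Lambda^2\le\langle y,m\rangle^2+\tau[y]$. Together with Lemma~\ref{lem:berwald}, we obtain
\begin{equation}\label{eq:weighted}
\Em\bigg[\frac{\langle y,\psi\rangle^2}{\psi_i\psi_j}\bigg]\ \le\ 10\,(mm^\tr+\tau)[y]\qquad\text{for all }y\in\rr^V.
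\end{equation}

For an edge $e$, let $y^e$ be the vector with entries $y_vI_e^v$. By \eqref{eq:ground}, \eqref{eq:DT}, \eqref{eq:weighted} and~\eqref{eq:gram},
\[
\tau[y]\ \le\ \sum_{e=ij}\frac1{w_e}\,\Em\bigg[\frac{\langle y^e,\psi\rangle^2}{\psi_i\psi_j}\bigg]\ \le\ 10\,\big((mm^\tr+\tau)\circ\sg\big)[y].
\]
That is, $\tau\preceq(mm^\tr+\tau)\circ(10\sg)$. By Schur's product theorem, entrywise multiplication by $10\sg$ preserves the order $\preceq$. Iterating $N$ times gives
\[
\tau\ \preceq\ \sum_{k=1}^N(mm^\tr)\circ(10\sg)^{\circ k}\ +\ \tau\circ(10\sg)^{\circ N}.
\]
All entries of $10\sg$ lie in $[0,1/20]$, so the proposition follows as $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:many}}

The proof has four steps.

\smallskip
\noindent\textbf{Step 1: the limit of $\tau_n$.}
By Lemma~\ref{lem:wire}\eqref{it:w3}, the entries of $\tau_n$ increase with the set $V_n$. So they converge to a kernel $\tau_\infty$ that does not depend on the exhaustion, and $\tau_\infty$ is invariant under automorphisms. The numbers $\bP_n(v\con\rho)=1-\tau_n(v,v)$ converge as well. Passing to the limit in Proposition~\ref{prop:IR}, we get
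\[
0\ \preceq\ \tau_\infty\ \preceq\ A_\infty
\]
on finitely supported vectors. Here $A_\infty$ is an invariant kernel with entries satisfying $0\le A_\infty(u,v)\le11\,\sg_\infty(u,v)/\beta$.

\smallskip
\noindent\textbf{Step 2: $\tau_\infty(o,\cdot)$ is square summable.}
If $\GG$ is nonamenable, then $\sg_\infty$ is a bounded operator on $\ell^2$, see~\cite[Ch.~6]{LP}. Then $A_\infty$ and $\tau_\infty$ are bounded too, and the claim follows.

If $\GG$ is amenable, we use that $\tau_\infty\circ\tau_\infty\preceq A_\infty\circ A_\infty$, by Schur's product theorem. For every finite vertex set $S$, this gives
\[
\frac1{|S|}\sum_{u,v\in S}\tau_\infty(u,v)^2\ \le\ \sum_vA_\infty(o,v)^2\ <\ \infty.
\]
Let $S$ run through a F{\o}lner sequence. For fixed $r$, the proportion of $u\in S$ whose ball of radius $r$ lies in $S$ tends to $1$. So the right side bounds the sum of $\tau_\infty(o,v)^2$ over every ball around $o$, and the claim follows.

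\smallskip
\noindent\textbf{Step 3: distant vertices rarely share a branch.}
Define
\begin{align*}
\sigma(u,z)\ &:=\ \one\{u=z\}+\beta\sum_{z'\sim z}\tau_\infty(u,z'),\\
\pi(u,v)\ &:=\ \tau_\infty(u,v)+\sum_z\sigma(u,z)\,\sigma(v,z).
\end{align*}
By Step~2, transitivity and the Cauchy--Schwarz inequality, $\pi(u,v)\to0$ uniformly as the distance between $u$ and $v$ grows. We claim that, for distinct $u,v\in V_n$,
\begin{equation}\label{eq:merge}
\bP_n(u\text{ and }v\text{ are joined by a path of $F$ that avoids }\rho)\ \le\ \pi(u,v).
\end{equation}

On this event, either $u$ and $v$ lie in the same free tree, or their paths to $\rho$ first meet at some $z\in V_n$. The first case has probability at most $\tau_\infty(u,v)$. In the second case, suppose that $z\notin\{u,v\}$, and delete the edges $z'z$ and $z''z$ by which the two paths enter $z$. In the resulting forest, $u,z'$ lie in one free tree and $v,z''$ lie in another. By Lemma~\ref{lem:wire}\eqref{it:w4}, the probability for given $z,z',z''$ is at most $\beta^2\tau_\infty(u,z')\,\tau_\infty(v,z'')$. If $z=v$, we delete only the edge $z'z$ and get the bound $\beta\,\tau_\infty(u,z')$. The case $z=u$ is symmetric. Summing proves~\eqref{eq:merge}.

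\smallskip
\noindent\textbf{Step 4: counting the trees.}
Fix $N$, and choose a set $S$ of $N$ vertices such that $\pi(u,v)\le N^{-3}$ for all distinct $u,v\in S$. Let $n$ be large, and let $X$ be the number of vertices of $S$ that are joined to $\rho$. Theorem~\ref{thm:perc} gives $\bE_nX\ge N/2$.

For distinct $u,v\in S$, Lemma~\ref{lem:wire}\eqref{it:w2} gives
\[
\bP_n(u\ncon\rho,\ v\ncon\rho)\ =\ \tau_n(u,v)+\frac{Z_{\{u,v\}}}{Z}\ \le\ \pi(u,v)+\bP_n(u\ncon\rho)\,\bP_n(v\ncon\rho).
\]
Hence $\Var X\le2N$, and $\bP_n(X<N/4)\le32/N$ by Chebyshev's inequality. By~\eqref{eq:merge}, some two vertices of $S$ are joined by a path avoiding $\rho$ with probability at most $1/N$.

Let $K$ be a ball that contains $S$. Let $\mathcal E_K$ be the event that at least $N/4$ vertices of $S$ lie in distinct components of the restriction of $F$ to $K$, each of which reaches the inner vertex boundary of $K$. We have shown that $\bP_n(\mathcal E_K)\ge1-33/N$ for all large $n$. The event $\mathcal E_K$ depends on finitely many edges, so the same bound holds in every wired limit.

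These events decrease as $K$ grows. On their intersection, one subset of $S$ works for all $K$, so there are at least $N/4$ infinite trees. Letting $N\to\infty$ completes the proof. \qed

\section{Final remarks}\label{s:finrem}

\subsection{Exact negative correlation}

Under the hypothesis of Theorem~\ref{thm:NC-cond}, the proof gives \eqref{eq:NC} exactly for every pair $e=ab$ and $f$ such that contracting $f$ lowers $R(a,b)$ by a factor $1-55\ve$ or more. The difficult pairs are those that are nearly independent in the spanning tree, and our estimates do not determine the sign for them.

\begin{question}
Is there $\ve>0$ such that \eqref{eq:NC} holds in every graph whose effective resistances are all at most $\ve$?
\end{question}

We also do not know whether $\bP(u\con v)$ is increasing in $\beta$, which would follow from Conjecture~\ref{conj:NC}. For this reason, our results do not show that there is a single critical point.

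\subsection{The resistance hypothesis}

In Theorem~\ref{thm:main} it is not enough to assume that the one resistance $R(v,\rho)$ is small. Join $v$ to $\rho$ by $k^2$ disjoint paths of length $k$, with unit weights. Then $R(v,\rho)=1/k$, while domination by Bernoulli percolation gives $\bP(v\con\rho)\le k^22^{-k}$.

The same domination shows that there are no infinite trees for $\beta\le1/d$ on a graph of degree $d$. So the threshold in Corollary~\ref{cor:pc}\eqref{it:pc2} has the correct order. We have not tried to optimize the numerical constants.

\subsection{Reinforced walks}

The measure $\nu$ in the proof of Lemma~\ref{lem:mom} describes the vertex-reinforced jump process~\cite{STZ,SZ}. Its density contains $(\det H)^{-1/2}$, which is log-convex, so our argument does not apply to it. The forest measure differs from $\nu$ by one factor of $\det H$, and this factor is what produces log-concavity.

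\subsection{Finite trees}

On $\zz^d$ with $d\ge3$ and $\beta$ large, \eqref{eq:lower} and Proposition~\ref{prop:IR} show that the sum of $\tau_\infty(0,v)$ over $|v|\le r$ has order $r^2/\beta$. This agrees with the pointwise asymptotics that were proved in~\cite{BCH} for limits of tori, which we do not recover. It would be interesting to have an infrared bound for every $\beta$ at which the forest percolates. The proof of Theorem~\ref{thm:many} would then give the conjecture of Halberstam and Hutchcroft for wired limits throughout that phase.

\end{document}
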